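\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath,enumitem,thm-restate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\title{A Tight Work-Depth Trade-off for\\ Monotone Connectivity and Shortest Paths Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $\eps>0$ and every density there is a graph with at most $n$ vertices and $m$ edges on which each depth-$d$ monotone circuit for $s,t$-connectivity has size at least
\[ n^{-\eps}\left(nm+(n/d)^3\right). \]
The bound is unconditional, and it holds for undirected graphs and for randomized circuits. Up to the factor $n^\eps$, it matches the parallel all-pairs shortest paths algorithm of Karczmarz and Sankowski [SODA'21], whose randomized version is a min-plus circuit. We obtain the following:
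\begin{enumerate}[label=(\arabic*)]
\item The monotone circuit complexity of $s,t$-connectivity is $n^{3-o(1)}$. To the best of our knowledge, no superquadratic lower bound was known, even for min-plus circuits computing the $s,t$-distance.
\item The Bellman-Ford algorithm is almost optimal among min-plus circuits at every density.
\item There are acyclic digraphs with $O(n)$-size reachability circuits on which every monotone circuit of depth $n^{o(1)}$ has size $n^{3-o(1)}$.
\end{enumerate}
The main ingredient is a transformation of an arbitrary monotone circuit into a fixed sequence of Floyd-Warshall-type steps. It increases the size by a polylogarithmic factor and the depth by a constant factor.
\end{abstract}

\section{Introduction}

Reachability and shortest paths are the standard examples of problems solved by dynamic programming. On a graph with $n$ vertices and $m$ edges, the Bellman-Ford algorithm performs $O(nm)$ operations in $O(n)$ rounds. Repeated squaring needs only $O(\log n)$ rounds, but $\Ot(n^3)$ operations, however sparse the graph is. The apparent need to pay this much for low depth is known as the \emph{transitive closure bottleneck}~\cite{KR90}.

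Building on~\cite{UY91,BHK17}, Karczmarz and Sankowski~\cite{KS21} interpolated between the two algorithms. For any $d\in[1,n]$, they compute all-pairs shortest paths (APSP) with $\Ot(nm+(n/d)^3)$ work and $\Ot(d)$ depth. In this paper we ask whether the two terms of this bound are necessary.

All these algorithms have a common form. Once the edge set is fixed, and the hub sets of~\cite{KS21} are sampled at random, they apply a predetermined sequence of minima and additions to the edge weights. That is, they are \emph{min-plus circuits}, the usual model of pure dynamic programming~\cite{Juk15}. Their reachability versions are \emph{monotone circuits}, built of AND and OR gates. The size of a circuit corresponds to work.

For a single pair of vertices, little has been known about the size of such circuits. Whether $s,t$-connectivity requires monotone circuits of cubic size is a long-standing question, open also for min-plus circuits; see~\cite{Juk15,JS16}.

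\subsection{Our Results and Related Work}

Fix a graph $H$ with vertices $s,t$. A \emph{connectivity circuit for $H$} has one input per edge, and decides whether the edges set to true contain an $s\to t$ path. Our main result determines the size of monotone connectivity circuits for all densities and depths.

\begin{restatable}{theorem}{tmain}\label{t:main}
Let $\eps>0$. For all sufficiently large $n$ and all $m\in[n,n^2]$, there is an undirected graph $H$ with at most $n$ vertices and at most $m$ edges such that every randomized monotone connectivity circuit for $H$ of depth $d$ has size at least $n^{-\eps}(nm+(n/d)^3)$.
\end{restatable}

The directed case follows by replacing each edge with two opposite arcs that read the same input. By a standard translation, recalled in Section~\ref{s:prelim}, the theorem also applies to distances.

\begin{corollary}\label{c:minplus}
The bound of Theorem~\ref{t:main} holds for randomized min-plus circuits that compute the $s,t$-distance in $H$. This is so even if all weights are $0$ or $1$, any multiplicative approximation is accepted, and $\max$ gates are allowed.
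\end{corollary}

The algorithm of~\cite[Section~3.1]{KS21} with sampled hubs is a randomized min-plus circuit of size $\Ot(nm+(n/d)^3)$ and depth $\Ot(d)$. Both bounds above are therefore tight up to $n^\eps$. In this model, connectivity of one pair in an undirected graph is almost as hard as APSP in a real-weighted digraph.

Setting $m=n^2$ and comparing with the Floyd-Warshall algorithm gives the following.

\begin{corollary}
The minimum size of a monotone circuit for $s,t$-connectivity on $n$ vertices, directed or undirected, is $n^{3-o(1)}$. The same holds for min-plus circuits for the $s,t$-distance.
\end{corollary}

On an acyclic digraph, processing the edges in topological order gives a circuit of linear size. Our second theorem shows that reducing its depth can make it almost cubic.

\begin{restatable}{theorem}{tdag}\label{t:dag}
For every $\eps>0$ there is $\delta>0$ such that the following holds for all sufficiently large $n$. There is an acyclic digraph with at most $n$ vertices and at most $n$ edges for which every randomized monotone connectivity circuit of depth at most $n^\delta$ has size at least $n^{3-\eps}$.
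\end{restatable}

These results concern circuits, and are not lower bounds for general parallel algorithms. Algorithms that branch on their input can be faster. Examples are Dijkstra's algorithm, the $m^{1+o(1)}$-time algorithm for negative weights~\cite{HLLZ26}, and the reachability algorithm with near-linear work and $n^{1/2+o(1)}$ depth~\cite{JLS19}. The deterministic hub selection of~\cite{KS21} also depends on the input. Theorem~\ref{t:main} shows that every polynomial improvement over the trade-off must use branching or non-monotone operations.

\paragraph{Earlier lower bounds.}
Cubic bounds are classical for the min-plus and the Boolean matrix product~\cite{Ker70,Pra75,Pat75,MG76}, and hence for the all-pairs problems. These proofs use the presence of $n^2$ outputs. For one pair, Karchmer and Wigderson~\cite{KW90} proved that monotone circuits have depth $\Omega(\log^2 n)$. Jukna and Schnitger~\cite{JS16} proved the optimality of Bellman-Ford for hop-bounded paths in a weaker model, switching networks.

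Closest to our $nm$ term are the bounds of Eppstein~\cite{Epp23} and of Hu and Kozma~\cite{HK24} for \emph{non-adaptive relaxation sequences}. Such a sequence keeps one distance label per vertex and relaxes edges in a fixed order. This model cannot express repeated squaring, Floyd-Warshall or hub sets.

\subsection{Further Related Work}

Potechin~\cite{Pot17} proved superpolynomial bounds for monotone switching networks for directed connectivity. He first analyzes networks whose states are labeled with known connections, and our shortcut programs are of a similar flavor. Another form of the transitive closure bottleneck is the impossibility of reducing the diameter with few shortcuts~\cite{Hes03}; see~\cite{BFHHS26} for shortcuts with Steiner vertices. Kociumaka and Polak~\cite{KP23} gave conditional evidence for the optimality of Bellman-Ford on hop-bounded paths.

\subsection{Technical Overview}

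As in~\cite{KW90}, we test a circuit on paths, which it should accept, and on cuts, which it should reject. Our path is a random self-avoiding walk of length $n^{1-\eps}$ in a de Bruijn graph. Its vertices at distance more than a constant are nearly independent.

\paragraph{From circuits to shortcut programs.}
A gate may compute a complicated function. We show that on the test inputs it can only certify connections between a polylogarithmic number of fixed vertices. The proof uses sunflowers, as in the approximation method of Razborov~\cite{Raz85,AB87}. The closure under almost-valid implications follows Rossman~\cite{Ros14}, and the global set of exceptional inputs follows lifting theorems~\cite{GGKS20,LMMPZ22}.

Usually the approximation method ends with a direct contradiction. That is impossible here, since Bellman-Ford has very simple gates. Instead, we extract a \emph{shortcut program}: a sequence of steps of the form ``if $a$ is connected to $c$ and $c$ to $b$, then record that $a$ is connected to $b$''.

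\paragraph{Shortcut programs are long.}
We track the blocks of the path that are spanned by long recorded connections. A new block can only start at a step whose three vertices are close to each other on the path, and a short program has few such steps.

An existing block grows by absorbing the next piece of the path. That piece is random, so the block has to wait until the program has tried a substantial fraction of all possible pieces with some vertex of this block. This generalizes the waiting argument of~\cite{Epp23,HK24}. A step serves only $O(1)$ blocks, so the waiting times add up.

If the pieces are single edges, we get $n$ waiting periods of length $m$, up to factors $n^{O(\eps)}$. In depth $d$, single edges can extend a connection by only $O(d)$ hops. We then use pieces of $O(d)$ hops, and get $n/d$ waiting periods of length $(n/d)^2$.

\section{Preliminaries}\label{s:prelim}

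A \emph{monotone circuit} consists of AND gates of fan-in two and OR gates of arbitrary fan-in. Its \emph{size} is the number of gates. The \emph{depth} of a gate is the maximum number of gates on a path from an input to it, with inputs having depth $0$. Constants can be eliminated from any circuit that computes a non-constant function, so we assume there are none. We identify a graph with the input vector of its edges.

A \emph{randomized} circuit of size $N$ and depth $d$ is a distribution over circuits of size at most $N$ and depth at most $d$ that is correct on each input with probability at least $2/3$.

A \emph{min-plus circuit} applies minima and binary additions to edge weights and to constants from $[0,\infty]$. Interpret the value $0$ as true and all positive values as false. Then $\min$ becomes OR, whereas $+$ and binary $\max$ become AND. The $s,t$-distance, or any multiplicative approximation of it, is $0$ exactly when the zero-weight edges connect $s$ to $t$. Hence Corollary~\ref{c:minplus} follows from Theorem~\ref{t:main}.

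A \emph{sunflower} with \emph{core} $C$ is a family of distinct sets, any two of which intersect exactly in $C$. We need only one external result.

\begin{fact}[\cite{ER60}]\label{f:sun}
Any family of more than $w!\,r^w$ distinct sets of size at most $w$ contains a sunflower of $r+1$ sets.
\end{fact}

\section{The Hard Instances}\label{s:inst}

Fix an integer $k\ge4$ and put $w=4k$. Until Section~\ref{s:final}, we use integer parameters $Q$, $j\in[1,k]$ and $L$, where
\[ V=[Q]^k,\qquad n=Q^k,\qquad q=Q^j,\qquad 1\le L\le n/Q. \]
All asymptotic notation refers to $Q\to\infty$, and the hidden constants depend only on $k$.

\paragraph{The graph.}
For a word $x\in[Q]^{k-j}$, let $\In(x)$ consist of the words of $V$ that end with $x$, and $\Out(x)$ of those that begin with $x$. We call these $q$-element sets \emph{classes}. Write $u\to v$ if $u\in\In(x)$ and $v\in\Out(x)$ for some $x$. A walk of $k$ steps along $\to$ appends $jk\ge k$ arbitrary letters. Thus exactly $q^k/n$ such walks lead from any vertex to any vertex.

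The undirected graph $H$ has vertex set $V\cup\{s,t\}$. It has an edge $uv$ for all $u\to v$ with $u\ne v$, and edges $sv$ and $vt$ for all $v\in V$. So it has at most $nq+2n$ edges.

\paragraph{The random cut.}
A \emph{coloring} is a function $y:V\cup\{s,t\}\to\{0,1\}$ with $y(s)=1$ and $y(t)=0$. Let $G_y$ consist of the edges of $H$ whose endpoints have equal colors. Clearly, $s$ and $t$ are not connected in $G_y$. We choose $y$ uniformly at random.

\paragraph{The random path.}
For each $x$ independently, choose a uniformly random bijection from $\In(x)$ to $\Out(x)$. Together these form a permutation $\sigma$ of $V$. Choose $v_1\in V$ uniformly, and let $v_{i+1}=\sigma(v_i)$ for $1\le i<L$. Put $v_0=s$, $v_{L+1}=t$ and $P=v_0v_1\ldots v_{L+1}$. The indices are called \emph{positions}.

An interval $J\subseteq[1,L]$ is \emph{good} if the vertices $v_i$, $i\in J$, are distinct and each class contains at most $q/2$ of them. Subintervals of good intervals are good. We call $P$ good if $[1,L]$ is good. In that case $P$ is a simple $s\to t$ path in $H$.

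Since $\sigma$ is a permutation, each $v_i$ with $i\in[1,L]$ is uniform and independent of $\sigma$. We can therefore reveal $P$ starting at any position and moving in either direction.

\begin{lemma}\label{l:spread}
Let $J=[i,i_0]\subseteq[1,L]$, let $i_0<i_1<\dots<i_r\le L$, and let $u_1,\ldots,u_r\in V$. Condition on the vertices at the positions of $J$. The probability that $[i,i_r-1]$ is good and $v_{i_x}=u_x$ for all $x$ is at most $p_1\cdots p_r$, where
\[ p_x=\begin{cases}2^k/n&\text{if } i_x-i_{x-1}\ge k,\\ 2/q&\text{otherwise.}\end{cases} \]
The symmetric bound holds for positions to the left of $J$.
\end{lemma}
\begin{proof}
Suppose that a good interval $[i,h]$ has been revealed, and $v_h\in\In(x)$. Then $v_{h+1}$ is uniform in $\Out(x)\setminus\{v_{i+1},\ldots,v_h\}$, which has at least $q/2$ elements. So each vertex comes next with probability at most $2/q$. Summing over the $q^k/n$ possible walks, the probability that $[i,h+k-1]$ is good and $v_{h+k}$ is a given vertex is at most $(q^k/n)(2/q)^k=2^k/n$.

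For $x=1,\ldots,r$ in turn, reveal the path up to position $i_x-k$ in the first case and $i_x-1$ in the second, and apply the corresponding estimate. The same argument with $\sigma^{-1}$ handles the other direction.
\end{proof}

\begin{lemma}\label{l:good}
The path $P$ is good with probability $1-o(1)$. For any set $U$ of $w+1$ vertices of $V$, the probability that $P$ is good and contains $U$ is $O(Q^{-w-1})$.
\end{lemma}
\begin{proof}
Let $\xi=2k/q+2^kL/n=O(1/Q)$. Consider the first $h$ for which $[1,h]$ is not good.

If $v_h$ repeats an earlier vertex, then $v_h=v_1$, because $\sigma$ is injective. By Lemma~\ref{l:spread}, summed over $h$, this has probability at most $\xi$.

Otherwise, one of the at most $2n$ classes is visited more than $q/2$ times. Then it is visited at $r=\lceil q/(2k)\rceil$ positions of $[1,h]$ that are congruent modulo $k$. By Lemma~\ref{l:spread}, this has probability at most
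\[ 2n\binom{L}{r}\left(\frac{2^kq}{n}\right)^r\le 2n\left(\frac{2^{k+1}ek}{Q}\right)^{r}=o(1), \]
as $r\ge Q/(2k)$.

For the second claim, we sum over the orderings of $U$, the first position, and the $w$ gaps between consecutive positions. This gives at most $(w+1)!\,(L/n)\,\xi^w$.
\end{proof}

\begin{definition}
A monotone circuit is a \emph{separator} if it accepts $G_y$ with probability at most $2^{-w-1}$ and, with probability at least $2/3$, the path $P$ is good and accepted.
\end{definition}

\begin{lemma}\label{l:sep}
Suppose that a randomized monotone circuit of size $N\ge1$ and depth $d$ computes a function that is true on all good paths $P$ and false on all graphs $G_y$. Then there is a separator of size $O(N)$ and depth $d+O(1)$.
\end{lemma}
\begin{proof}
A majority of $O(1)$ independent copies has error at most $2^{-w-3}$ on each input. By Markov's inequality, some fixed outcome of the random choices has error at most $2^{-w-1}$ both on the random cut and on the random path conditioned on being good. Lemma~\ref{l:good} finishes the proof.
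\end{proof}

\section{From Circuits to Shortcut Programs}\label{s:normal}

\begin{definition}
A \emph{shortcut program} is a sequence of \emph{instructions}, each a $3$-element subset of $V\cup\{s,t\}$. It is executed on a path $P$ as follows. Every unordered pair of vertices has a \emph{rank}, initially $1$ for the edges of $P$ and $\infty$ for all other pairs. An instruction selects a pair of largest rank among its three pairs. It lowers that rank to one plus the maximum of the other two ranks, if this value is smaller.

The program \emph{succeeds with rank $D$} if $P$ is good and the final rank of $\{s,t\}$ is at most $D$.
\end{definition}

Note that after an instruction, each of its three pairs has rank at most one plus the maximum rank of the other two. Also, pairs of finite rank consist of vertices of $P$. The goal of this section is the following lemma.

\begin{lemma}\label{l:normal}
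If there is a separator of size $N\le n^3$ and depth $d$, then there is a shortcut program with $O(N\log^{3w}n)$ instructions that succeeds with rank $wd+1$ with probability at least $1/2$.
\end{lemma}

Fix such a separator. In this section we treat its inputs as gates too, so there are $O(n^3)$ gates.

\subsection{Patterns}

A \emph{pattern} $F$ consists of a set $S\subseteq V$ with $|S|\le w$, called its \emph{support}, and a partition of $S\cup\{s,t\}$ into parts. A coloring \emph{obeys} $F$ if it is constant on each part. For $C\subseteq S$, the \emph{restriction} $F|_C$ is the induced partition of $C\cup\{s,t\}$. Let $\kappa=O(1)$ be the number of partitions of a $(w+2)$-element set. There are $O(n^w)$ patterns.

Any coloring of $C$ that obeys $F|_C$ extends to a coloring of $S$ that obeys $F$. Indeed, a part meeting $C\cup\{s,t\}$ inherits its color, and the other parts can be colored arbitrarily. Consequently,
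\begin{equation}\label{e:extend}
\Pr[\,y\text{ obeys }F\mid y|_C\,]\ge 2^{-w}\qquad\text{whenever $y|_C$ obeys $F|_C$.}
\end{equation}

We now build a set $\mathcal E$ of \emph{exceptional} colorings, starting from $\mathcal E=\emptyset$. A \emph{counterexample} for a gate $g$ and a pattern $F$ is a coloring $y\notin\mathcal E$ that obeys $F$ and has $g(G_y)=0$. Let $\eta=n^{-w-4}$. While the counterexamples for some pair $(g,F)$ form a non-empty set of probability at most $\eta$, we add them to $\mathcal E$. Each pair is used at most once, so in the end
\[ \Pr[y\in\mathcal E]=O(n^{3+w}\eta)=o(1). \]

With respect to the final $\mathcal E$, we say that $F$ \emph{forces} $g$ if $(g,F)$ has no counterexamples. By construction, $F$ forces $g$ whenever its counterexamples have probability at most $\eta$. A pattern that forces $g$ is \emph{minimal for $g$} if no restriction to a proper subset of its support forces $g$. Every pattern that forces $g$ has a restriction that is minimal for $g$.

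\begin{lemma}\label{l:few}
Each gate has $O(\log^w n)$ minimal patterns.
\end{lemma}
\begin{proof}
Let $p=\lceil 2^w\ln(1/\eta)\rceil=O(\log n)$, and suppose that $g$ has more than $\kappa\,w!\,(\kappa p)^w$ minimal patterns. They have more than $w!\,(\kappa p)^w$ distinct supports. By Fact~\ref{f:sun}, some $\kappa p+1$ supports form a sunflower with a core $C$, and at most one of them equals $C$. Hence there are minimal patterns $F_1,\ldots,F_p$ that have the same restriction $F$ to $C$, and whose supports properly contain $C$ and are disjoint outside $C$.

A counterexample for $(g,F)$ obeys $F$. It obeys no $F_i$, because each $F_i$ forces $g$. Conditioned on $y|_C$, the events that $y$ obeys $F_i$ are independent. By~\eqref{e:extend}, the counterexamples thus have probability at most $(1-2^{-w})^p\le\eta$. So $F$ forces $g$, contrary to the minimality of $F_1$.
\end{proof}

\subsection{The Program}

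\begin{proof}[Proof of Lemma~\ref{l:normal}]
Let $Z_g$ be the union of the supports of the minimal patterns for $g$. We process the gates in topological order. For an AND gate with inputs $g',g''$, we append to the program $w$ copies of the list of all $3$-element subsets of $Z_{g'}\cup Z_{g''}\cup\{s,t\}$. By Lemma~\ref{l:few}, the program has $O(N\log^{3w}n)$ instructions.

Call a good path $P$ \emph{lost} if, for some AND gate with inputs $g',g''$, it contains the supports of a minimal pattern for $g'$ and of a minimal pattern for $g''$ whose union has more than $w$ vertices. By Lemmas~\ref{l:good} and~\ref{l:few}, the probability of this is
\[ O(n^3\log^{2w}n\cdot Q^{-w-1})=o(1), \]
since $Q^w=n^4$.

Fix a good path $P$ that is accepted and not lost. We claim that every gate $g$ with $g(P)=1$ has a minimal pattern $F_g$ with two properties:
\begin{enumerate}[label=(\roman*)]
\item its support lies on $P$;
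\item once the instructions of all gates up to $g$ have been executed, any two vertices in the same part of $F_g$ form a pair of rank at most $1+w\cdot\mathrm{depth}(g)$.
\end{enumerate}
Both properties are inherited by restrictions. It is therefore enough to find any pattern that has them and forces $g$. We proceed by induction.

If $g$ is the input of an edge $uv$ of $P$, take the pattern with support $\{u,v\}\cap V$ whose only non-singleton part is $\{u,v\}$. If $g$ is an OR gate, take $F_{g'}$ for any input $g'$ of $g$ with $g'(P)=1$.

Let $g$ be an AND gate with inputs $g',g''$. As $P$ is not lost, the supports of $F_{g'}$ and $F_{g''}$ have at most $w$ vertices together. On their union, let $F$ be the finest partition in which each part of $F_{g'}$ and of $F_{g''}$ lies within one part. A coloring that obeys $F$ obeys both patterns, so $F$ forces $g$.

Two vertices in one part of $F$ are linked by a sequence $x_0,\ldots,x_e$ of distinct vertices, with $e\le w+1$, in which consecutive vertices share a part of $F_{g'}$ or $F_{g''}$. The consecutive pairs have rank at most $\rho=1+w(\mathrm{depth}(g)-1)$. After the $i$-th copy of the list appended for $g$, where $i<e$, the pair $\{x_0,x_{i+1}\}$ has rank at most $\rho+i$. This proves the claim.

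Finally, let $g$ be the output gate. If $s$ and $t$ were in different parts of $F_g$, then by~\eqref{e:extend} with $C=\emptyset$, a random coloring would obey $F_g$ with probability at least $2^{-w}$. The circuit would then accept $G_y$ with probability at least $2^{-w}-o(1)$, which a separator does not do. So $s$ and $t$ share a part, and the program succeeds on $P$ with rank $wd+1$. The probability of this is at least $2/3-o(1)\ge1/2$.
\end{proof}

\section{A Lower Bound for Shortcut Programs}\label{s:lower}

In this section we set $L=n/Q$ and prove the following.

\begin{lemma}\label{l:lower}
If a shortcut program with $T$ instructions succeeds with rank $D$ with probability at least $1/2$, then $T=\Omega\big((n^2q+(n/D)^3)/Q^3\big)$.
\end{lemma}

We obtain the two terms from one argument, with two settings of parameters:
\[ \text{(A)}\quad \theta=0,\ \ \Lambda=n^2q;\qquad\qquad \text{(B)}\quad \theta=k-1,\ \ \Lambda=n^3. \]
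We use setting (B) only when $D\le\sqrt n$, because otherwise $(n/D)^3\le n^2q$. In both settings, let
\[ \ell=2k+\theta D,\qquad z=6k,\qquad \Gamma=(4z+6)\ell,\qquad M=\left\lfloor\frac{\Lambda}{n\ell^2Q}\right\rfloor. \]
We have $\ell=O(\sqrt n)=o(L)$ and $M\to\infty$. It suffices to derive a contradiction from the assumption
\begin{equation}\label{e:T}
T\le\frac{\Lambda}{\ell^3Q^3}.
\end{equation}
Note that~\eqref{e:T} implies $T\le n^3$ and $T/M=O(L/(\ell Q))$.

\subsection{Typical Paths}

The \emph{span} of a pair or triple of positions is its maximum minus its minimum. A pair is \emph{proper} if its span exceeds $\theta$. A triple is \emph{proper} if its three pairs are proper and its span is at least $2k$. Thus a proper triple has a gap of at least $k$ between consecutive elements, and in setting (B) both gaps are at least $k$. By Lemma~\ref{l:spread}, for a proper triple in $[1,L]$ and any three vertices,
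\begin{equation}\label{e:triple}
\Pr[P\text{ is good and has these vertices at these positions}]\le 4^k/\Lambda.
\end{equation}

The \emph{time} of an instruction is its index in the program. For an interval $J$ of positions and a time $\tau$, consider the instructions of time at least $\tau$ that contain some $v_i$ with $i\in J$. Let $\Pi(J,\tau)$ be the set of vertex pairs contained in the first $M$ of them, or in all of them if there are fewer. This set has at most $3M$ elements, and depends only on the vertices at the positions of $J$.

\begin{lemma}\label{l:typical}
With probability $1-o(1)$, the path $P$ is good and satisfies the following.
\begin{enumerate}[label=(T\arabic*)]
\item At most $L/(\ell Q)$ proper triples in $[1,L]$ of span at most $\Gamma$ have an instruction as their vertex set.
\item There is no interval $J$ with right end $h\in[1,L]$, and time $\tau$, such that each of the ranges
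\[ I_x=\big(h+(4x-1)\ell,\ h+(4x+2)\ell\,\big]\cap[1,L],\qquad x=1,\ldots,z, \]
contains a proper pair whose vertices form an element of $\Pi(J,\tau)$. The same holds with left and right exchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{e:T} and~\eqref{e:triple}, the expected number of triples in (T1), counted as zero when $P$ is not good, is at most
\[ L\Gamma^2\cdot 6T\cdot4^k/\Lambda=O\big(L/(\ell Q^3)\big). \]
So (T1) follows from Markov's inequality.

For (T2), fix $J$ and $\tau$, and condition on the vertices at the positions of $J$. This fixes $\Pi(J,\tau)$. In each range there are at most $(3\ell)^2$ choices of positions and at most $6M$ choices of vertices for them. The ranges are at distance more than $\ell\ge k$ from each other and from $J$. In Lemma~\ref{l:spread}, the first position of each pair therefore contributes $2^k/n$. The second contributes at most $2^k/q$ in setting (A), and $2^k/n$ in setting (B). In both settings the product is at most $4^kn/\Lambda$.

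Hence, the probability that $P$ is good and violates (T2) for this $J$ and $\tau$ is at most
\[ \left(54\cdot4^k\ell^2Mn/\Lambda\right)^z=O(Q^{-z})=O(n^{-6}). \]
There are $O(n^5)$ choices of $J$, $\tau$ and the direction.
\end{proof}

Fix a path $P$ that satisfies Lemma~\ref{l:typical} and on which the program succeeds with rank $D$. The rest of the argument is deterministic. We identify the vertices of $P$ with their positions.

\subsection{Growing Blocks}

Along with the execution of the program, we maintain a family of intervals of positions, called \emph{blocks}. Between instructions, any two blocks are at distance more than $2\ell$. Initially the blocks are $[0,\Gamma]$ and $[L+1-\Gamma,L+1]$. We use three operations:
\begin{itemize}
\item A \emph{seed} adds, as a new block, the interval spanned by a proper triple that is an instruction and has span at most $\Gamma$. It is applied only if this interval is not already contained in a block.
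\item An \emph{extension} is applied for an instruction $\{a,c,b\}$ that is a proper triple of span more than $\Gamma$, where $|b-c|\le\ell$ and both $a$ and $c$ are within distance $\ell$ of one block. It enlarges this block to the smallest interval that also contains $b$. So it moves at most one end of the block, by at most $2\ell$.
\item After a seed or an extension, while two blocks are within distance $2\ell$, a \emph{merge} replaces them with the smallest interval containing both.
\end{itemize}

\begin{lemma}\label{l:blocks}
One can apply at most one seed or extension per instruction so that, in the end, the only block is $[0,L+1]$.
\end{lemma}
\begin{proof}
Call a pair \emph{$\rho$-short} if its span is at most $2k+\theta\rho$. Call it \emph{$\rho$-covered} if both of its elements are within distance $\theta\rho$ of one block. We maintain the invariant that every pair of rank $\rho\le D$ is $\rho$-short or $\rho$-covered. It holds for the edges of $P$, and it is not harmed when blocks grow.

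Suppose that an instruction lowers the rank of $\{a,b\}$ to $\rho\le D$. Then $\{a,c\}$ and $\{c,b\}$ have rank at most $\rho-1$, where $c$ is its third vertex.

If both pairs are $(\rho-1)$-covered, then $c$ is within distance $\ell$ of both blocks. So the two blocks coincide, and $\{a,b\}$ is $\rho$-covered. Otherwise, we may assume by symmetry that $\{c,b\}$ is $(\rho-1)$-short. In particular, $|b-c|\le\ell$.

First, suppose that the triple is not proper. If its span is less than $2k$, or $|a-b|\le\theta$, or $|a-c|\le\theta$, then $\{a,b\}$ is $\rho$-short. In the remaining case we have $|b-c|\le\theta$. Then $\{a,b\}$ arises from $\{a,c\}$ by moving one element by at most $\theta$, so it is $\rho$-short or $\rho$-covered.

Now suppose that the triple is proper. If its span is at most $\Gamma$, we apply a seed if needed, and $a,b$ end up in one block. If its span exceeds $\Gamma$, then $|a-c|>\Gamma-\ell>\ell$, so $\{a,c\}$ is $(\rho-1)$-covered. We apply an extension, and $\{a,b\}$ becomes $\rho$-covered.

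In the end, $\{0,L+1\}$ has rank at most $D$ and span more than $\ell$. So both of its elements are within distance $\ell$ of one block. Each of them also lies in a block, and distinct blocks are more than $2\ell$ apart. Hence that one block contains both.
\end{proof}

Let $\beta$ be the number of seeds applied. Distinct seeds use distinct triples. None of them contains $0$ or $L+1$, since such a triple would lie in an initial block. By (T1), we have $\beta\le L/(\ell Q)$. There are at most $\beta+1$ merges.

The \emph{life} of a block lasts from its creation (initially, by a seed, or by a merge) until it takes part in a merge or the program ends. There are at most $2\beta+3$ lives. For each life and each of the two ends of the block, we group the extensions that move this end into consecutive \emph{runs}. A run ends, and is called \emph{complete}, as soon as it has moved the end by more than $(4z+4)\ell$. So every run moves its end by at most $\Gamma$, and each life has at most two incomplete runs.

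\begin{lemma}\label{l:runs}
There are at most $6T/M$ complete runs.
\end{lemma}
\begin{proof}
Consider a complete run that moves a right end, starting from position $h$. Let $\tau_1$ and $\tau_2$ be the times of its first and last extension. Let $i$ be the left end of the block just before time $\tau_2$, and put $J=[\max(0,i-\ell),h]$.

For $x=1,\ldots,z$, take the extension $\{a,c,b\}$ by which the right end first exceeds $h+4x\ell$. Then
\[ h+4x\ell<b\le h+(4x+2)\ell\qquad\text{and}\qquad b-\ell\le c\le h+(4x+1)\ell. \]
These positions are at most $L$, because the run is complete. So $\{c,b\}$ is a proper pair in the range $I_x$ of (T2).

Moreover, $i-\ell\le a\le h+(4x+1)\ell$. If we had $a>h$, the triple would have span at most $\Gamma$, which is not the case for an extension. Therefore $a\in J$.

We conclude that more than $M$ instructions with times in $[\tau_1,\tau_2]$ contain a vertex of $J$. Otherwise all $z$ pairs above would belong to $\Pi(J,\tau_1)$, contradicting (T2). We charge the run to these instructions.

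Consider two such runs whose time intervals share a time $\tau$. They belong to different lives, so just before time $\tau$ their blocks are distinct. Call them $B$ and $B'$, with $B$ to the left of $B'$. The block $B'$ is not merged before the last extension of its run. Just before that extension, it is thus still more than $2\ell$ to the right of the block containing $B$. The interval $J$ of the run of $B$ ends inside $B$. Hence the two intervals $J$ are disjoint.

An instruction has three vertices, so it is charged by at most three runs that move a right end. The same holds for left ends.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:lower}]
The total length covered by the blocks is $2\Gamma$ initially, and $L+1$ in the end by Lemma~\ref{l:blocks}. It grows by at most $\Gamma$ per seed, $2\ell$ per merge and $\Gamma$ per run. By Lemma~\ref{l:runs},
\[ L+1\le 2\Gamma+\beta\Gamma+2\ell(\beta+1)+2(2\beta+3)\Gamma+\frac{6T}{M}\Gamma=O(\ell+L/Q)=o(L). \]
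This contradiction shows that~\eqref{e:T} is false. Finally, $\ell=O(1)$ in setting (A) and $\ell=O(D)$ in setting (B).
\end{proof}

\section{Proofs of the Main Theorems}\label{s:final}

Below we write $\bar n$ and $\bar m$ for the parameters $n$ and $m$ of the theorems, and keep $n=Q^k$.

\subsection{General Graphs}

\tmain*
\begin{proof}
Choose an integer $k\ge\max(4,7/\eps)$, and let $Q=\lfloor(\bar n/3)^{1/(k+1)}\rfloor$. Let $j\le k$ be the largest integer with $3Q^{k+j}\le\bar m$. We have $j\ge1$, since $\bar m\ge\bar n$. The graph $H$ of Section~\ref{s:inst} has at most $\bar n$ vertices and at most $3nq\le\bar m$ edges.

By the choice of $Q$, we have $n=\Omega(\bar n/Q)$. If $j<k$, then $nq=\Omega(\bar m/Q)$. If $j=k$, then $nq=n^2=\Omega(\bar m/Q^2)$.

Take a randomized connectivity circuit for $H$ of size $N$ and depth $d\ge1$. Lemma~\ref{l:sep}, with $L=n/Q$, gives a separator of size $O(N)$ and depth $O(d)$. If its size is at most $n^3$, then Lemmas~\ref{l:normal} and~\ref{l:lower} yield
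\[ N=\Omega\left(\frac{n^2q+(n/d)^3}{Q^3\log^{3w}n}\right)=\Omega\left(\frac{\bar n\bar m+(\bar n/d)^3}{Q^6\log^{3w}n}\right). \]
If its size exceeds $n^3$, the same bound holds trivially. We have $Q^6\le\bar n^{6/(k+1)}$ and $6/(k+1)<\eps$, so the theorem follows for large $\bar n$.
\end{proof}

\subsection{Acyclic Graphs}

For acyclic graphs we use much shorter paths. A simpler argument then replaces Section~\ref{s:lower}.

\begin{lemma}\label{l:short}
Suppose that $2kD^2\le L$. If a shortcut program with $T$ instructions succeeds with rank $D$ with probability at least $1/2$, then $T=\Omega(n^3/L^3)$.
\end{lemma}
\begin{proof}
Call an instruction \emph{wide} if its vertices occupy three positions in $[1,L]$ that are pairwise at distance at least $k$. By Lemma~\ref{l:spread}, the probability that $P$ is good and some instruction is wide is at most $L^3\cdot6T\cdot4^k/n^3$. It is thus enough to show that the program cannot succeed without a wide instruction.

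Suppose there is none. We claim that every pair of rank $\rho\le D$ either has span at most $k\rho$ (\emph{type 1}), or lies within distance $k\rho^2$ of one end of $P$ (\emph{type 2}). This holds for the edges of $P$. Let $\{a,b\}$ receive rank $\rho$ from pairs $\{a,c\}$ and $\{c,b\}$ of smaller rank.
\begin{itemize}
\item If both are of type 2, they are near the same end, as they share $c$ and $2kD^2\le L$. So $\{a,b\}$ is of type 2.
\item If one is of each type, then $\{a,b\}$ is of type 2, because $k(\rho-1)^2+k(\rho-1)\le k\rho^2$.
\item If both are of type 1 and the triple contains $0$ or $L+1$, then $\{a,b\}$ is of type 2, because $2k(\rho-1)\le k\rho^2$.
\item If both are of type 1 and the triple lies in $[1,L]$, then two of its positions are at distance less than $k$. So $|a-b|\le k\rho$, and $\{a,b\}$ is of type 1.
\end{itemize}
The pair $\{0,L+1\}$ is of neither type, so its rank exceeds $D$.
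\end{proof}

\tdag*
\begin{proof}
Choose an integer $k\ge\max(4,22/\eps)$, and let
\[ \delta=\frac{1}{k+5},\qquad Q=\left\lfloor(\bar n/3)^{1/(k+4)}\right\rfloor,\qquad j=1,\qquad L=Q^3\le n/Q. \]
The digraph consists of $s$, $t$, and $L$ copies of $V$ arranged in layers. It has an arc from $u$ in one layer to $v$ in the next whenever $u\to v$ and $u\ne v$. It also has all arcs from $s$ to the first layer and from the last layer to $t$. The numbers of vertices and of arcs are both at most $3Q^{k+4}\le\bar n$.

Take a randomized connectivity circuit for this digraph, of size $N$ and depth at most $\bar n^\delta\le Q$. Let every arc read the input of the corresponding edge of $H$. The resulting function is true on each good path $P$. It is false on each $G_y$, since an $s\to t$ path in the digraph projects to an $s\to t$ walk in $H$.

By Lemmas~\ref{l:sep} and~\ref{l:normal}, either $N=\Omega(n^3)$, or some program with $O(N\log^{3w}n)$ instructions succeeds with rank $D=O(Q)$ with probability at least $1/2$. For large $Q$ we have $2kD^2\le L$, so Lemma~\ref{l:short} applies. Since $n=\Omega(\bar n/Q^4)$, in both cases
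\[ N=\Omega\left(\frac{n^3}{Q^9\log^{3w}n}\right)=\Omega\left(\frac{\bar n^3}{Q^{21}\log^{3w}n}\right). \]
As $21/(k+4)<\eps$, this is at least $\bar n^{3-\eps}$ for large $\bar n$.
\end{proof}

\end{document}
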